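\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsfonts, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divi}{div}
\newcommand{\sym}{\mathcal{R}_s}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[Finite generation of multi-symbolic Rees algebras]{Finite generation of multi-symbolic Rees algebras over strongly F-regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
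Let $A$ be an excellent strongly F-regular domain. We prove that every multi-symbolic Rees algebra of divisorial ideals of $A$ is finitely generated, and hence is strongly F-regular and Cohen-Macaulay. It follows that F-finite F-regular rings are strongly F-regular. We also show that the theorem fails for splinters, by constructing a three-dimensional splinter which is not F-regular.
\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be an ideal of pure height one in a strongly F-regular ring $A$. Watanabe \cite{Wa} asked whether the symbolic Rees algebra $\sym(I)=\bigoplus_{n\ge0}I^{(n)}U^n$ must be Cohen-Macaulay if it is Noetherian. Singh \cite[Theorem 5.1]{Si00} proved that $\sym(I)$ is strongly F-regular, assuming finite generation of the multi-symbolic Rees algebra $\sym(I,J)$, where $[I]+[J]+[\omega]=0$ in the divisor class group. It is now known that finite generation of $\sym(I)$ itself is enough; see \cite{Ha} and the introduction of \cite{DST}. What remains is the conjecture that these algebras are always finitely generated, stated in \cite[Section 1]{AHP}. We prove this conjecture, and so remove the finiteness hypothesis altogether:

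\begin{theorem}\label{main}
Let $A$ be an excellent strongly F-regular domain, and let $I_1,\dots,I_k$ be ideals of pure height one. Then $\sym(I_1,\dots,I_k)$ is finitely generated over $A$ and is strongly F-regular. In particular, it is Cohen-Macaulay.

Suppose that $A$ is F-finite and local, of dimension $d$ and F-signature $s$. Then for every ideal $I$ of pure height one, $\sym(I)$ is module-finite over its subalgebra generated in degrees at most $1/s$, and is generated over $A$ in degrees less than $(d+1)/s$.
\end{theorem}

Finite generation was known in dimension two, where the class group is torsion, and in dimension three and characteristic $p>5$ through the minimal model program \cite{HX, Bi, BMP}; see the discussions in \cite{AHP, DST}. The analogue for klt singularities in characteristic zero follows from \cite{BCHM}. Datta, Schwede and Tucker \cite{DST} proved a related finiteness theorem for monoid algebras, using Diophantine approximation. Our proof does not use birational geometry. For each discrete valuation $v$, we show that the amount by which $v(I^{(n)})$ exceeds its linear approximation is too small to be explained by an irrational slope, and must therefore vanish for some $n$. A count of free summands then bounds $n$ by $1/s$. This last count extends the use of the F-signature to bound torsion in divisor class groups, which is due to Carvajal-Rojas \cite{CR}; see also \cite{Po}.

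Combining Theorem \ref{main} with a theorem of Aberbach, Huneke and Polstra \cite{AHP}, we show in Section \ref{applications} that F-finite F-regular rings are strongly F-regular. We also deduce finite generation of the multi-section rings of globally F-regular projective varieties.

It is natural to ask how far the hypothesis on $A$ can be weakened. F-purity is not enough, by a familiar example recalled in Section \ref{examples}. A closer condition is that $A$ be a \emph{splinter}, i.e., a direct summand of each of its module-finite extensions. Splinters of positive characteristic are known to be F-regular when they are excellent and $\mathbb Q$-Gorenstein \cite{Si99}, or F-finite with Noetherian anti-canonical algebra \cite{CEMS}. We show that Theorem \ref{main} is false for splinters, and thereby that splinters need not be F-regular:

\begin{theorem}\label{splinter}
In every characteristic $p>0$ there is an F-finite complete local splinter of dimension three, with an isolated singularity, whose anti-canonical symbolic Rees algebra is not Noetherian. This ring is not weakly F-regular.
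\end{theorem}

We do not settle whether weak F-regularity localizes, so the case of an arbitrary weakly F-regular ring remains open. Nor do we treat the broader conjecture of \cite{DST} on split-F-regular subalgebras of function fields.

\section{Preliminaries}

All rings have prime characteristic $p$, and $q=p^e$ ranges over the powers of $p$. Normal domains are understood to be Noetherian. F-finite Noetherian rings are excellent by \cite{Ku}.

\begin{definition}
A Noetherian domain $A$ is \emph{strongly F-regular} if for every prime $P$ and every nonzero $c\in A$, the $A_P$-linear map $A_P\to A_P^{1/q}$ with $1\mapsto c^{1/q}$ is pure for some $q$.
\end{definition}

For F-finite $A$ this is the usual condition that the map $A\to A^{1/q}$ with $1\mapsto c^{1/q}$ split for some $q$. Such rings are normal and Cohen-Macaulay. We use the criterion of \cite[Theorem 3.3]{HH89}: a reduced F-finite ring $A$ is strongly F-regular provided this splitting exists for a single nonzerodivisor $c$ for which $A_c$ is regular.

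Let $A$ be a normal domain with fraction field $K$. For a Weil divisor $D$ on $\Spec A$, put
$$
A(D)=\{f\in K^\times : \divi f+D\ge0\}\cup\{0\}.
$$
For divisors $D_1,\dots,D_k$, put
$$
\cR(D_1,\dots,D_k)=\bigoplus_{n_1,\dots,n_k\ge0}A(n_1D_1+\dots+n_kD_k)\,U_1^{n_1}\dotsm U_k^{n_k}.
$$
When the $I_i=A(D_i)$ are ideals, this is the multi-symbolic Rees algebra $\sym(I_1,\dots,I_k)$ of \cite{Si00}. Up to isomorphism the algebra depends only on the classes of the $D_i$, so the two families of algebras are the same.

Suppose $A$ is also F-finite and local. Set $\rho_q=[K^{1/q}:K]$, and let $a_q(M)$ be the largest rank of a free $A$-module direct summand of $M^{1/q}$. By \cite[Theorems 4.9 and 4.11]{Tu}, there is a real number $s(A)\le1$, the \emph{F-signature} of $A$, such that
\begin{equation}\label{signature}
\lim_{q\to\infty}\frac{a_q(A(E))}{\rho_q}=s(A)\qquad\text{for every divisor }E.
\end{equation}
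By \cite{AL}, $s(A)>0$ precisely when $A$ is strongly F-regular.

The following two lemmas are standard. We regard any $A$-linear map $A(E)^{1/q}\to A$ as a $K$-linear map $K^{1/q}\to K$.

\begin{lemma}\label{twist}
Let $A$ be a normal domain and let $\varphi:A(E)^{1/q}\to A$ be $A$-linear. Then $\varphi\big(A(qD+E)^{1/q}\big)\subseteq A(D)$ for every divisor $D$.
\end{lemma}

\begin{proof}
It suffices to check this at each height one prime $P$. If $A(D)_P=gA_P$, then $A(qD+E)_P^{1/q}=gA(E)_P^{1/q}$, and $\varphi$ maps this into $gA_P$.
\end{proof}

\begin{lemma}\label{free}
Let $A$ be an F-finite domain. There is a nonzero $c\in A$ such that for every $q$ there is a free $A$-submodule $G_q\subseteq A^{1/q}$ with $cA^{1/q}\subseteq G_q$.
\end{lemma}

\begin{proof}
Choose a free submodule $G_p\subseteq A^{1/p}$ and a nonzero $c_0\in A$ with $c_0A^{1/p}\subseteq G_p$. Inductively, let $G_{pq}$ have as basis the products of the basis elements of $G_q$ with the $q\,$th roots of those of $G_p$. Induction gives
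$$
c_0^{\,1+1/p+\dots+p/q}A^{1/q}\subseteq G_q .
$$
The exponent is less than $2$, so $c=c_0^2$ works.
\end{proof}

\section{Symbolic powers and valuations}\label{valuations}

Let $A$ be a normal domain and $D$ a divisor. Write $R=\cR(D)$, with graded pieces $R_n=A(nD)U^n$. Let $v:K^\times\to\ZZ$ be a valuation which is nonnegative on $A$, and set
$$
v_n=\min\{v(f): 0\ne f\in A(nD)\}.
$$
This sequence is subadditive, and $v_n\ge-nv(g)$ for any nonzero $g\in A(-D)$. Hence
$$
\sigma=\lim_{n\to\infty}\frac{v_n}{n}=\inf_{n\ge1}\frac{v_n}{n}
$$
is a real number. Define
$$
\theta_n=v_n-n\sigma,\qquad \mu_r=\min\{\theta_1,\dots,\theta_r\}.
$$
Then $\theta_n\ge0$ and $\theta_n/n\to0$. If $R$ is finitely generated, the infimum defining $\sigma$ is attained at the degree of a generator, so $\theta_n=0$ for some $n\ge1$.

Extend $v$ to a real valuation $w$ of $L=K(U)$ by
$$
w\Big(\sum f_nU^n\Big)=\min_n\big(v(f_n)-n\sigma\big),
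$$
and let $O$ be the valuation ring of $w$. Then $R\subseteq O$, and $\theta_n$ is the least value of $w$ on $R_n$. We extend $K$-linear maps $K^{1/q}\to K$ to $L$-linear maps $K^{1/q}(U)\to L$. Note that $K^{1/q}(U)$ has dimension $\rho_q$ over $L$.

For the rest of this section $A$ is F-finite, local and strongly F-regular, and $s=s(A)$. The main estimate is the following.

\begin{proposition}\label{estimate}
With $c$ as in Lemma \ref{free}, we have
$$
\sum_{r\ge1}\mu_r\le\frac{v(c)}{s}.
$$
\end{proposition}

\begin{proof}
Fix $q$, and write $\rho=\rho_q$, $a=a_q(A)$ and $W=K^{1/q}(U)$. Let $e_1,\dots,e_\rho$ be an $A$-basis of $G_q$; it is also an $L$-basis of $W$. By a lattice we mean a finitely generated $O$-submodule of $W$ which spans $W$. A lattice $\Lambda$ is free of rank $\rho$, since $O$ is a valuation ring. Let $\delta(\Lambda)$ be the value under $w$ of the determinant of a basis of $\Lambda$ with respect to $e_1,\dots,e_\rho$. Larger lattices have smaller $\delta$.

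Choose $f\in A(qD)$ with $v(f)=v_q$, and put $u=f^{1/q}U\in W$. As $W/L$ is purely inseparable of degree $\rho$, multiplication by $u$ has determinant $u^\rho$. Therefore
\begin{equation}\label{shift}
\delta(u\Lambda)=\delta(\Lambda)+\rho\,\theta_q/q
\end{equation}
for every lattice $\Lambda$.

Let $\Lambda_r$ be the lattice spanned over $O$ by $A^{1/q},uA^{1/q},\dots,u^rA^{1/q}$. Since $u^jA^{1/q}\subseteq A(jqD)^{1/q}U^j$, Lemma \ref{twist} shows that
\begin{equation}\label{intoR}
\varphi(u^jA^{1/q})\subseteq R_j\qquad\text{for all }\varphi\in\operatorname{Hom}_A(A^{1/q},A)\text{ and }j\ge0.
\end{equation}
This applies to $c$ times each coordinate function of the basis $e_1,\dots,e_\rho$. Hence $c\Lambda_r\subseteq\bigoplus Oe_i$. We also have $\bigoplus Oe_i\subseteq\Lambda_0$, so
\begin{equation}\label{bounds}
\delta(\Lambda_0)\le0\qquad\text{and}\qquad\delta(\Lambda_r)\ge-\rho\,v(c).
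\end{equation}

Now choose an $A$-linear surjection $\Phi:A^{1/q}\to A^a$, and let $r\ge1$. By \eqref{intoR},
$$
\Phi(\Lambda_r)=O^a\qquad\text{and}\qquad\Phi(u\Lambda_{r-1})\subseteq\xi O^a,
$$
where $\xi\in O$ is an element with $w(\xi)=\mu_r$. Take a basis of $\Lambda_r$ adapted to a splitting $\Lambda_r\cong(\Lambda_r\cap\ker\Phi)\oplus O^a$. The matrix of the inclusion $u\Lambda_{r-1}\subseteq\Lambda_r$ then has entries in $O$, and $a$ of its rows are divisible by $\xi$. Thus $\delta(u\Lambda_{r-1})\ge\delta(\Lambda_r)+a\mu_r$. By \eqref{shift},
$$
a\mu_r\le\delta(\Lambda_{r-1})-\delta(\Lambda_r)+\rho\,\theta_q/q .
$$
Summing these inequalities and using \eqref{bounds}, we get
$$
\frac{a_q(A)}{\rho_q}\,(\mu_1+\dots+\mu_r)\le v(c)+r\,\frac{\theta_q}{q}.
$$
Keeping $r$ fixed and letting $q\to\infty$ gives $s(\mu_1+\dots+\mu_r)\le v(c)$.
\end{proof}

\begin{corollary}\label{attained}
There is an integer $n\ge1$ with $\theta_n=0$.
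\end{corollary}

\begin{proof}
The sequence $\mu_r$ is nonincreasing and summable, so $r\mu_r\to0$. Suppose every $\theta_n$ is positive. Then $\theta_m<\mu_{m-1}$ for infinitely many $m$. For such an $m$, choose $n<m$ with $\theta_n=\mu_{m-1}$. The number
$$
m\theta_n-n\theta_m=mv_n-nv_m
$$
is positive, and it is an integer. Hence $m\mu_{m-1}=m\theta_n\ge1$ for infinitely many $m$, a contradiction.
\end{proof}

The integer $n$ obtained in this way may depend on $v$. The next proposition, which does not assume that $R$ is Noetherian, removes this dependence.

\begin{proposition}\label{uniform}
Let $N=\lfloor1/s\rfloor$. A prime ideal $Q$ of $R$ which contains $R_1,\dots,R_N$ contains $R_n$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Suppose that $z=fU^n\in R_n$ is not in $Q$, where $n\ge1$. Fix $q$. For $0\le i\le N$ define integers $k_i$ and $j_i$ by
$$
k_in=iq+j_i,\qquad0\le j_i<n,
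$$
and put $y_i=f^{k_i/q}U^i$ and $a_i=a_q(A(-j_iD))$. For $1\le\alpha\le a_i$, choose elements $b_{i\alpha}\in A(-j_iD)^{1/q}$ and $A$-linear maps $\varphi_{i\alpha}:A(-j_iD)^{1/q}\to A$ such that $\big(\varphi_{i\alpha}(b_{i\beta})\big)_{\alpha,\beta}$ is the identity matrix. Consider the square matrix $M$ of size $a_0+\dots+a_N$ with entries
$$
M_{i\alpha,\,l\beta}=\varphi_{i\alpha}(y_i^{-1}y_l\,b_{l\beta})\in L .
$$
It is obtained by evaluating the $L$-linear forms $\varphi_{i\alpha}(y_i^{-1}\,\cdot\,)$ on the vectors $y_lb_{l\beta}$ of $K^{1/q}(U)$. So its rank is at most $\rho_q$.

Let $h\ge0$ be an integer with $k_l-k_i+hq\ge0$. Then
$$
f^{\,k_l-k_i+hq}A(-j_lD)\subseteq A\big(q(l-i+hn)D-j_iD\big),
$$
and Lemma \ref{twist} gives
$$
z^hM_{i\alpha,\,l\beta}\in A\big((l-i+hn)D\big)\,U^{l-i+hn}.
$$
Taking $h$ large shows that all entries of $M$ lie in $R_Q$. When $l>i$ we may take $h=0$, so these entries lie in $R_{l-i}\subseteq Q$. The blocks with $l=i$ are identity matrices. Thus $M$ is block triangular modulo $QR_Q$ with identity diagonal, and so is invertible. Consequently
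$$
(N+1)\min_{0\le j<n}a_q(A(-jD))\le a_0+\dots+a_N\le\rho_q .
$$
Dividing by $\rho_q$ and using \eqref{signature}, we obtain $(N+1)s\le1$. This contradicts the choice of $N$.
\end{proof}

\begin{theorem}\label{local}
Let $A$ be an F-finite strongly F-regular local ring, $D$ a divisor, and $N=\lfloor1/s(A)\rfloor$. Then $R=\cR(D)$ is module-finite over $R'=A[R_1,\dots,R_N]$. In particular, $R$ is finitely generated over $A$.
\end{theorem}

\begin{proof}
Let $m=N!$ and consider the fractional ideal
$$
\mathfrak b=\sum_{n=1}^NA(nD)^{m/n},
$$
where the powers are ordinary powers. Note that $\mathfrak bU^m\subseteq R'$.

Let $v$ be any discrete valuation of $K$ which is nonnegative on $A$, and let $Q$ be the prime ideal of $R$ on which the associated valuation $w$ is positive. By Corollary \ref{attained}, $Q$ does not contain every $R_n$ with $n\ge1$. By Proposition \ref{uniform}, it follows that $\theta_n=0$ for some $1\le n\le N$. Hence $v(\mathfrak b)=m\sigma$.

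For any $n\ge1$ and $g\in A(nD)$, we therefore have $v(g^m)\ge mn\sigma=v(\mathfrak b^n)$ for all such $v$. By the valuative criterion for integral closure over a Noetherian domain \cite[Section 6.8]{SH}, $g^m$ is integral over $\mathfrak b^n$. So $(gU^n)^m$ is integral over $A[\mathfrak bU^m]$, and $R$ is integral over $R'$. Finally, $R'$ is an excellent domain with fraction field $K(U)$. Its normalization is module-finite over it and contains $R$.
\end{proof}

\section{Multi-symbolic Rees algebras}

We now deduce Theorem \ref{main}. The first step is known (see \cite{Wa, Ha, DST}), and we include the short proof.

\begin{proposition}\label{Fregular}
Let $A$ be an F-finite strongly F-regular domain. If $R=\cR(D)$ is finitely generated over $A$, then $R$ is strongly F-regular.
\end{proposition}

\begin{proof}
Choose a nonzero $c\in A$ such that $A_c$ is regular and $D$ is principal on $\Spec A_c$. Then $R_c$ is a polynomial ring over $A_c$, and so is regular. Let $\varphi:A^{1/q}\to A$ be $A$-linear with $\varphi(c^{1/q})=1$. Send $f^{1/q}U^{n/q}$ to $\varphi(f^{1/q})U^{n/q}$ if $q$ divides $n$, and to zero otherwise. By Lemma \ref{twist} this defines an $R$-linear map $R^{1/q}\to R$, and it takes $c^{1/q}$ to $1$.
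\end{proof}

\begin{lemma}\label{gamma}
An excellent strongly F-regular local domain $(A,\fm)$ has a faithfully flat local extension $A'$ which is F-finite and strongly F-regular.
\end{lemma}

\begin{proof}
Choose a nonzero $c$ with $A_c$ regular. The $\Gamma$-construction \cite[Section 6]{HH94}, applied to the completion of $A$, gives a faithfully flat local extension $A'$ such that $A'$ is F-finite, $\fm A'$ is its maximal ideal, and $A'_c$ is regular. In particular $A'$ is reduced.

Let $\zeta$ generate the socle of the injective hull $E$ of $A/\fm$. Strong F-regularity gives $cF^e(\zeta)\ne0$ for some $e$. Now $E\otimes_AA'$ is the injective hull of the residue field of $A'$, its socle is generated by $\zeta\otimes1$, and $cF^e(\zeta\otimes1)\ne0$ by faithful flatness. So the map $A'\to A'^{1/q}$ with $1\mapsto c^{1/q}$ is pure, hence split, and $A'$ is strongly F-regular.
\end{proof}

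The argument for the next lemma appears in \cite[Section 2]{AHP}.

\begin{lemma}\label{global}
Let $I$ be an ideal of pure height one in a normal domain $A$. If $\sym(I)\otimes_AA_P$ is Noetherian for every prime $P$, then $\sym(I)$ is Noetherian.
\end{lemma}

\begin{proof}
Given $P$, there is an $m$ such that $(I^{(m)})^n$ and $I^{(mn)}$ agree at $P$ for all $n$. By \cite{Br}, the powers of $I^{(m)}$ have only finitely many associated primes altogether. Those of height at least two are not contained in $P$, so the equalities hold on a neighborhood of $P$. By quasi-compactness, one value of $m$ works on all of $\Spec A$.

The $m\,$th Veronese subring of $\sym(I)$ is therefore Noetherian. As a module over this subring, $\sym(I)$ is a direct sum of $m$ modules, each isomorphic to an ideal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $k=1$, and write $R=\cR(D)$. For a prime $P$ of $A$, take $A_P\to A'$ as in Lemma \ref{gamma}. Reflexive hulls commute with flat base change, so $R\otimes_AA'$ is the algebra of a divisor on $\Spec A'$. It is finitely generated by Theorem \ref{local}, and strongly F-regular by Proposition \ref{Fregular}. Both properties descend to $R\otimes_AA_P$ by faithful flatness, as does the Cohen-Macaulay property. Lemma \ref{global} now gives the case $k=1$.

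For $k>1$ we use Singh's observation \cite[Proposition 3.2]{Si00} that multi-symbolic Rees algebras are iterated symbolic Rees algebras. By induction, $B=\cR(D_1,\dots,D_{k-1})$ is an excellent strongly F-regular domain. For a height one prime $P$ of $A$, the ring $B\otimes_AA_P$ is a polynomial ring over $A_P$, in which $P$ generates a height one prime. Let $\widetilde P$ be its contraction to $B$. Since $B=\bigcap_P(B\otimes_AA_P)$, the height one primes of $B$ are the $\widetilde P$ and the contractions of the height one primes of $K[U_1,\dots,U_{k-1}]$. If $D_k=\sum m_PP$, put $\widetilde D=\sum m_P\widetilde P$. Then
$$
B(n\widetilde D)=\bigoplus_{n_1,\dots,n_{k-1}\ge0}A(n_1D_1+\dots+n_{k-1}D_{k-1}+nD_k)\,U_1^{n_1}\dotsm U_{k-1}^{n_{k-1}} .
$$
So $\cR(D_1,\dots,D_k)$ is the algebra of the divisor $\widetilde D$ over $B$, and the case $k=1$ applies.

It remains to bound the degrees of the generators when $(A,\fm)$ is F-finite and local. Keep the notation of Theorem \ref{local}. Let $J$ be the ideal of $R$ generated by $R_1,\dots,R_N$, and let $z\in R_n$ with $n\ge(d+1)N$. Then $z$ satisfies an equation $z^h+b_1z^{h-1}+\dots+b_h=0$ with $b_i\in R'_{in}\subseteq J^{i(d+1)}$. So $z$ is integral over $J^{d+1}$.

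The localization of $R$ at $\mathfrak M=\fm+R_+$ is strongly F-regular of dimension $d+1$. In such a ring the integral closure of the $(d+1)$st power of an ideal lies in that ideal, by the Brian\c con-Skoda theorem of \cite[Section 5]{HH90}. Thus $z\in JR_{\mathfrak M}$, and $z\in J$ because $J$ is homogeneous. Hence $R$ is generated in degrees less than $(d+1)N$.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
The bound $1/s$ in Theorem \ref{main} is sharp. Let $A$ be the $n\,$th Veronese subring of $k[[X_1,\dots,X_d]]$, where $k$ is perfect and $d,n\ge2$. Then $s(A)=1/n$; see \cite{Si05}. Let $I$ be the contraction to $A$ of the ideal $(X_1)$, and let $v$ be the order valuation of the power series ring. Then $v(I^{(j)})=n\lceil j/n\rceil$. So $\sigma=1$ and $\theta_j=n-j$ for $1\le j\le n$.

The element $X_1^nU^n$ has value zero under $w$, whereas $w$ is positive in degrees $1,\dots,n-1$. Hence $\sym(I)$ is not integral over its subalgebra generated in degrees less than $n$.
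\end{example}

\begin{example}
Singh's theorem also has a part about F-pure rings, and there finite generation is not automatic. Let $A$ be the homogeneous coordinate ring of an ordinary plane cubic $C$, so that $A$ is F-pure. Let $D$ be the cone over a divisor of degree zero and infinite order on $C$, and let $v$ be the valuation given by the grading. Then $v_n=1$ for every $n\ge1$. Hence $\theta_n=1$ for every $n\ge1$, and $\cR(D)$ is not Noetherian.
\end{example}

\section{Applications to tight closure theory}\label{applications}

A ring is \emph{weakly F-regular} if its ideals are tightly closed, and \emph{F-regular} if all its localizations are weakly F-regular. Aberbach, Huneke and Polstra \cite{AHP} proved that an excellent weakly F-regular local ring with a canonical module is strongly F-regular if its anti-canonical algebra is Noetherian on the punctured spectrum. They pointed out that finite generation would then give the following result.

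\begin{theorem}\label{weakstrong}
Let $A$ be an excellent domain whose local rings have canonical modules, for instance an F-finite domain. If $A$ is F-regular, then it is strongly F-regular.
\end{theorem}

\begin{proof}
We may assume $(A,\fm)$ is local. By induction on the dimension, $A_P$ is strongly F-regular for every $P\ne\fm$. By Theorem \ref{main}, the anti-canonical algebra is Noetherian on the punctured spectrum, so the theorem of \cite{AHP} applies.
\end{proof}

Weakly F-regular algebras of finite type over an uncountable field are F-regular by a theorem of Murthy; see \cite[Theorem 8.1]{HH94}. For these algebras all three notions of F-regularity therefore coincide.

\begin{corollary}
Let $X$ be a globally F-regular projective variety over an F-finite field $k$, and let $D_1,\dots,D_r$ be Weil divisors on $X$. Then
$$
\bigoplus_{n_1,\dots,n_r\in\ZZ}H^0\big(X,\cO_X(n_1D_1+\dots+n_rD_r)\big)
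$$
is a finitely generated $k$-algebra.
\end{corollary}

\begin{proof}
We may assume $\dim X\ge1$. Treating each choice of signs separately, it suffices to consider the sum over $\NN^r$. The section ring $A$ of an ample Cartier divisor $H$ is strongly F-regular \cite[Proposition 5.3]{SS}. Applying Theorem \ref{main} to the cones over the $D_j$, we see that
$$
\bigoplus_{n\in\NN^r,\ i\in\ZZ}H^0\big(X,\cO_X(n_1D_1+\dots+n_rD_r+iH)\big)
$$
is finitely generated over $k$. Hence so is its part of degree $i=0$.
\end{proof}

\section{Splinters}

In this section we prove Theorem \ref{splinter}. The ring is a cone over the plane blown up in nine points of a cubic. Krah and Vial \cite{KV} showed that over a finite field such a surface is not a splinter. We take the points to be very general instead.

Let $k$ be an uncountable algebraically closed field of characteristic $p$, and let $C\subset\mathbb P^2_k$ be a smooth ordinary cubic. Choose nine points of $C$ which, together with $\cO_C(1)$, are $\ZZ$-linearly independent in $\Pic C$. Let $X$ be the blow-up of these points, and write $C$ also for the strict transform. Then $C\sim-K_X$ and $C^2=0$, so $C$ is nef. The restriction $\Pic X\to\Pic C$ is injective, and consequently:
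\begin{enumerate}
\item[(a)] $\cO_C(C)$ has infinite order in $\Pic C$;
\item[(b)] every curve on $X$ meets $C$.
\end{enumerate}
By the vanishing theorems of Serre and Fujita, there is a very ample divisor $H$ such that $H^1(X,\cO_X(iH))=0$ for all $i\in\ZZ$, and $nC+H$ is base point free for all $n\ge0$. Let $(A,\fm)$ be the completion of $\bigoplus_{i\ge0}H^0(X,\cO_X(iH))$ at its homogeneous maximal ideal. This is an F-finite normal domain of dimension three. Its punctured spectrum $V$ is regular, and $H^1(V,\cO_V)=0$.

Let $T$ be the base change to $\Spec A$ of the line bundle $\Spec_X\bigoplus_{i\ge0}\cO_X(iH)$, with projection $g:T\to X$. Then $T$ is regular and proper over $A$. Identifying $X$ with the zero section, we have $T\setminus X=V$ and $\cO_T(-X)=g^*\cO_X(H)$. Put
$$
\overline\Delta=g^{-1}(C),\qquad\Delta=\overline\Delta\cap V .
$$
These are regular and irreducible, and $\overline\Delta$ meets $X$ transversally in $C$. Since $C\sim-K_X$, the ideal $\omega=A(-\Delta)$ is a canonical ideal of $A$. Note also that $\cO_T(n\overline\Delta-X)=g^*\cO_X(nC+H)$ is globally generated for $n\ge0$.

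For a normal domain $B$ which is a module-finite extension of $A$, let $\pi:T'\to T$ be the normalization of $T$ in the fraction field of $B$. Put $X'=\pi^{-1}(X)$ and $V'=\pi^{-1}(V)$. The ring $B$ is complete local, and $V'$ is its punctured spectrum. Since $V'$ is normal of dimension two, Grothendieck's finiteness theorem \cite[Exp.~VIII]{SGA2} shows that $H^1(V',\mathcal L)$ has finite length for every invertible sheaf $\mathcal L$.

\begin{lemma}\label{poles}
For $n\ge0$ we have $H^0(V',\cO(n\pi^*\Delta))=H^0(T',\cO(n\pi^*\overline\Delta))$.
\end{lemma}

\begin{proof}
First let $B=A$. A section with a pole of order $i>0$ along $X$ would give a nonzero section of $\cO_X(nC-iH)$. This is impossible, because $C$ is nef and $(nC-iH)\cdot C<0$.

In general, let $z$ be a section on $V'$. The $j\,$th coefficient of its minimal polynomial over the fraction field of $A$ lies in $H^0(V,\cO(jn\Delta))$, and so has no pole along $X$. Hence $z$ has no pole along $X'$.
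\end{proof}

The case $r\ge3$ in the next proof is an argument of Totaro \cite{To}.

\begin{lemma}\label{surface}
If $Y$ is an integral surface and $Y\to X$ is finite, then the preimage of $C$ in $Y$ is connected.
\end{lemma}

\begin{proof}
We may replace $Y$ by a larger cover, and purely inseparable covers are homeomorphisms. So assume $Y$ is normal and Galois over $X$ with group $G$. Then $G$ acts transitively on the $r$ connected components of the preimage of $C$.

Suppose $r=2$, and let $G_0$ be the stabilizer of a component. The double cover $Y/G_0\to X$ has trivial inertia over $C$, so it is \'etale there. By (b) and purity of the branch locus, it is \'etale everywhere. This is impossible, since $X$ is simply connected.

Suppose $r\ge3$. Let $\widetilde Y$ be a resolution of $Y$. The pullback of $C$ to $\widetilde Y$ is a sum $C_1+\dots+C_r$ of nonzero effective divisors with disjoint supports. Each $C_i$ is nef and $C_i\cdot C_j=0$ for all $i,j$. By the Hodge index theorem the $C_i$ are numerically proportional. So $\mathcal M=\cO(aC_1-bC_2)$ lies in $\Pic^0\widetilde Y$ for some positive integers $a$ and $b$. By (a), $\mathcal M$ has infinite order on a component of $C_1$ which dominates $C$. On the other hand, $\mathcal M$ is trivial on $C_3$.

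It follows that $\Pic^0\widetilde Y$ contains a nonzero abelian variety $Z$ which restricts trivially to the normalization of each component of $C_3$. Dually, there is a nonconstant morphism $\widetilde Y\to Z^\vee$ which contracts these components. By numerical proportionality it contracts all components of all the $C_i$. The pullback of a general hyperplane section of $Z^\vee$ is then a nonzero nef effective divisor which is disjoint from every $C_i$. Being nef, it is not contracted to a finite subset of $X$. Its image contains a curve disjoint from $C$, contrary to (b).
\end{proof}

\begin{lemma}\label{cone}
{\rm(1)} Every prime divisor of $V$ meets $\Delta$.

{\rm(2)} For every $B$ as above, $\pi^{-1}(\Delta)$ is connected.
\end{lemma}

\begin{proof}
(1) Suppose $\Gamma$ is a prime divisor of $V$ disjoint from $\Delta$. Its closure $\overline\Gamma$ in $T$ cuts out a nonzero effective divisor $\Gamma_0$ on $X$, and cuts out $iC$ on $\overline\Delta$ for some $i\ge0$. Computing the degree of $\cO_T(\overline\Gamma)$ on $C$ in two ways gives $\Gamma_0\cdot C=-i\,H\cdot C$. Since $C$ is nef, $i=0$. Then $\Gamma_0$ is disjoint from $C$, contrary to (b).

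(2) Suppose $\pi^*\Delta=D_1+D_2$, where the $D_i$ are nonzero effective divisors on $V'$ with disjoint supports. Taking closures in $T'$ gives $\pi^*\overline\Delta=\overline D_1+\overline D_2$. We first show that $\overline D_1$ and $\overline D_2$ are disjoint.

Choose a nonzero $c\in B$ which kills $H^1(V',\cO)$. For every $n\ge1$ there is an exact sequence on $V'$
$$
0\to\cO\to\cO(nD_1)\oplus\cO(nD_2)\to\cO(n\pi^*\Delta)\to0 .
$$
So for each $z\in H^0(V',\cO(n\pi^*\Delta))$ we can write $cz=z_1+z_2$ with $z_i\in H^0(V',\cO(nD_i))$.

Suppose $x\in\overline D_1\cap\overline D_2$. Let $P_i\subset\cO_{T',x}$ be the prime ideal of a component of $\overline D_i$ through $x$. Let $\delta$ and $\tau$ be local equations of $\overline\Delta$ and $X$ at $\pi(x)$. Take for $z$ a global section of $\cO_T(n\overline\Delta-X)$ which generates this sheaf at $\pi(x)$, so that $\delta^nz$ is a unit multiple of $\tau$. By Lemma \ref{poles}, $\delta^nz_i\in\cO_{T',x}$. Since $z_1$ has no pole along $D_2$, we have $\delta^nz_1\in P_2^{(n)}$, and likewise $\delta^nz_2\in P_1^{(n)}$. Thus
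$$
c\tau\in P_1^{(n)}+P_2^{(n)}\qquad\text{for all }n.
$$
The ring $\cO_{T',x}$ is excellent and normal, so its completion is a domain. By Chevalley's lemma, any given power of its maximal ideal contains $P_i^{(n)}$ for $n$ large. Hence $c\tau=0$, a contradiction.

So $\pi^{-1}(C)$ is the disjoint union of the nonempty closed sets $\overline D_1\cap X'$ and $\overline D_2\cap X'$. Each irreducible component of $X'$ is a surface which is finite over $X$. By Lemma \ref{surface} it meets exactly one of the $\overline D_i$. Let $X'_i$ be the union of the components which meet $\overline D_i$.

The closed fiber $X'$ is connected by Zariski's connectedness theorem, so $X'_1\cap X'_2$ is nonempty. This intersection has no isolated point. Indeed, at a closed point $x$ of $X'$ the completion of $\cO_{T',x}$ is a three-dimensional domain, and by Grothendieck's connectedness theorem \cite[Exp.~XIII, Th\'eor\`eme 2.1]{SGA2} its quotient by a local equation of $X$ has connected punctured spectrum. Therefore $X'_1\cap X'_2$ contains a curve. By (b) this curve meets $\pi^{-1}(C)$, so some component of $X'$ meets both $\overline D_i$. This is a contradiction.
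\end{proof}

The use of Artin-Schreier covers below to kill Frobenius-fixed classes goes back to the equational lemma of Hochster and Huneke \cite{HH92}. Here it reduces the splinter property to the connectedness just proved.

\begin{proof}[Proof of Theorem \ref{splinter}]
We first show that $A$ is a splinter. Let $E=H^3_\fm(\omega)=H^2(V,\cO(-\Delta))$, the injective hull of the residue field.

Since $C$ is ordinary, it has a connected \'etale $\ZZ/p$-cover $C'\to C$, whose class $\alpha\in H^1(C,\cO_C)$ is nonzero and fixed by Frobenius. We regard $\alpha$ as an element of
$$
H^1(\Delta,\cO_\Delta)=\bigoplus_{i\le0}H^1(C,\cO_C(iH)).
$$
It has degree zero, so it is killed by $\fm$. It is the class of the cover $\Delta'=\Delta\times_CC'$ of $\Delta$. This cover is nontrivial and regular, hence irreducible. As $H^1(V,\cO_V)=0$, the connecting map $H^1(\Delta,\cO_\Delta)\to E$ is injective. The image $\zeta$ of $\alpha$ therefore generates the socle of $E$.

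Suppose $A$ is not a splinter. Then for some normal domain $B$ as above, the inclusion $A\to B$ does not split. So $\zeta$ maps to zero in
$$
E\otimes_AB=H^2(V',\cO(-D)),\qquad\text{where }D=\pi^*\Delta .
$$
It follows that $\pi^*\alpha\in H^1(D,\cO_D)$ is the restriction of a class $\beta\in H^1(V',\cO_{V'})$. The latter space is finite dimensional over $k$, so $F-1$ is surjective on each of its $F$-stable subspaces. Applying this to the kernel of restriction to $D$, we may arrange that $F(\beta)=\beta$.

Let $Z$ be any of $V$, $V'$ and $D$. Then $H^0(Z,\cO_Z)$ is module-finite over $A$; for $Z=D$ this holds because $H^1(V',\cO(-D))$ has finite length. So $F-1$ is surjective on $H^0(Z,\cO_Z)$ by Hensel's lemma, and the Artin-Schreier sequence gives
\begin{equation}\label{AS}
H^1_{\text{\'et}}(Z,\ZZ/p)=H^1(Z,\cO_Z)^{F=1}.
\end{equation}
Hence the pullback of $\Delta'$ to $D$ extends to a $\ZZ/p$-torsor over $V'$. After replacing $B$ by its normalization in a component of this torsor, the pullback of $\Delta'$ to $D$ becomes trivial. We may enlarge $B$ further and then discard a purely inseparable extension, which does not affect \'etale covers. So we may assume that $B$ is Galois over $A$ with group $G$, and that there is a morphism $\lambda:D\to\Delta'$ over $\Delta$.

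By Lemma \ref{cone}(2), $D$ is connected. Any two such morphisms therefore differ by an element of $\ZZ/p$. This gives a homomorphism $\chi:G\to\ZZ/p$ with
$$
\lambda\circ\gamma=\chi(\gamma)\cdot\lambda\qquad\text{for all }\gamma\in G .
$$
Since $\Delta'$ is irreducible, $\lambda$ is surjective. Since $G$ is transitive on the geometric fibers of $D\to\Delta$, it follows that $\chi$ is surjective. Moreover $\ZZ/p$ acts freely on $\Delta'$, so the inertia group of every point of $D$ lies in $\ker\chi$. Thus $V'/\ker\chi\to V$ is a connected $\ZZ/p$-cover which is \'etale over $\Delta$. By Lemma \ref{cone}(1) and purity of the branch locus, it is \'etale over all of $V$. This contradicts \eqref{AS}, because $H^1(V,\cO_V)=0$. So $A$ is a splinter.

Next consider the anti-canonical algebra $\cR(\Delta)$. Let $v$ be the order valuation of the two-dimensional regular local ring of $T$ at the generic point of $C$, and let $\delta$ and $\tau$ be equations of $\overline\Delta$ and $X$ there. Let $n\ge1$ and $z\in A(n\Delta)$. By Lemma \ref{poles}, $z$ is a section of $\cO_T(n\overline\Delta)$. Its restriction to $C$ is a section of $\cO_C(nC)$, and so is zero by (a). Thus $v(\delta^nz)\ge1$. Equality holds for some $z$, since $\cO_T(n\overline\Delta-X)$ is globally generated. In the notation of Section \ref{valuations} we get $v_n=1-n$, so $\sigma=-1$ and $\theta_n=1$ for all $n\ge1$. Hence $\cR(\Delta)$ is not Noetherian.

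By Theorem \ref{main}, $A$ is not strongly F-regular. Since $A$ has an isolated singularity, weak F-regularity would imply F-regularity. So $A$ is not weakly F-regular, by Theorem \ref{weakstrong}.
\end{proof}

\end{document}
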